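\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,url}
\usepackage[text={5.8in,9in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Mod}{\operatorname{Mod}}

\title{Maximal Contact Structures on Brieskorn Singularity Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed contact 3-manifold is Stein cobordant to the Brieskorn sphere $\Sigma(2,3,13)$ with its canonical contact structure. Hence the Stein cobordism relation has a maximal element in dimension three. More generally, for $2\le p\le q\le r$, the link of $x^p+y^q+z^r=0$ receives a Stein cobordism from every closed contact 3-manifold if and only if $1/p+1/q+2/r<1$. This sharpens a theorem of Karakurt and \"Ozt\"urk, in which the singularity depends on the given contact manifold.
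\end{abstract}
\maketitle

\section{Introduction}

The link of an isolated complex surface singularity carries a contact structure formed by its complex tangencies. This \emph{canonical} contact structure is Stein fillable, and up to contactomorphism it depends only on the oriented 3-manifold \cite{CNP}. We write $\Sigma(p,q,r)$ for the link of the Brieskorn singularity $x^p+y^q+z^r=0$ with its canonical contact structure. The exponents are integers greater than one and need not be coprime.

This paper concerns Stein cobordisms that end at such links. Etnyre and Honda showed that every closed contact 3-manifold $Y$ is Stein cobordant to a Stein fillable one \cite{EH}, and Li and Mak showed that the target can be a circle bundle \cite{LM}. Karakurt and \"Ozt\"urk proved that it can be the link of a proper almost rational singularity \cite[Theorem~1.1]{KO}. Their target is $\Sigma(2,2g+1,(4g+2)n+1)$, where $g$ is the genus of an open book for $Y$ and $n$ depends on its monodromy. In all these results the target varies with $Y$.

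Call a contact 3-manifold \emph{maximal} if every closed contact 3-manifold is Stein cobordant to it. The existence of maximal elements for Stein cobordism is discussed by Bowden, Crowley and Stipsicz \cite{BCS}, and is left open by Lazarev \cite{La} and by Conway and Etnyre \cite[Remark~1.8]{CoE}. Those papers deal mainly with higher dimensions. Our first result settles the three-dimensional case and removes the dependence on $Y$ from the theorem of Karakurt and \"Ozt\"urk.

\begin{theorem}\label{thm:max}
Let $2\le p\le q\le r$ and suppose that
\begin{equation}\label{eq:ineq}
\frac1p+\frac1q+\frac2r<1 .
\end{equation}
Then every closed contact 3-manifold is Stein cobordant to $\Sigma(p,q,r)$. In particular, every closed contact 3-manifold is Stein cobordant to $\Sigma(2,3,13)$.
\end{theorem}

After preliminaries in Sections~\ref{s:contact} and~\ref{s:brieskorn}, we prove this in Section~\ref{s:construction}. We first find, for each $h\ge1$, one contact manifold $Y_h$ that receives a Stein cobordism from every open book of genus $h$ with connected binding. We then construct a Stein cobordism from $Y_h$ to an open book of genus one with connected binding. It follows that $Y_1$ is maximal. A computation with Dehn twists places $Y_1$ below the five smallest solutions of \eqref{eq:ineq}.

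The first step adapts a commutator argument due to Baykur, Korkmaz and Monden \cite{BKM}, which was used to produce arbitrarily large Stein fillings in \cite{BV,DKP,BMV}. The monodromy of $Y_1$ is exactly the element found by Dalyan, Korkmaz and Pamuk \cite[Lemma~2.3]{DKP}. The second step rests on Avdek's Liouville connect sum \cite{Av}. There is also recent work on the abundance of genus one open books \cite{OS,G1}, and \cite{G2} cites a preprint announcing that every Legendrian link has support genus at most one. Results of that kind lead to cobordisms to genus one open books, but not to a fixed target, and we do not use them.

Some singularity links are known not to be maximal. The contact invariant in Heegaard Floer homology rules out rational singularities \cite[Theorem~1.2]{KO}, \cite{BP}. Baykur, N\'emethi and Plamenevskaya showed that many links have arbitrarily large Stein fillings, but that links of minimally elliptic singularities do not \cite{BNP}. In Section~\ref{s:obstruction} we use the Calabi--Yau caps of Li, Mak and Yasui \cite{LMY} to show that Theorem~\ref{thm:max} is sharp.

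\begin{theorem}\label{thm:sharp}
Let $2\le p\le q\le r$ and suppose that \eqref{eq:ineq} fails. Then $b_2^+$ is bounded on the exact fillings of $\Sigma(p,q,r)$, and there is no exact symplectic cobordism from $\Sigma(2,3,13)$ to $\Sigma(p,q,r)$. In particular $\Sigma(p,q,r)$ is not maximal.
\end{theorem}

In Section~\ref{s:examples} we give examples, among them the following.

\begin{corollary}\label{cor:seifert}
Let $a_1,\dots,a_n\ge2$ be pairwise coprime, with $n\ge3$. The canonical contact structure on the Seifert homology sphere $\Sigma(a_1,\dots,a_n)$ is maximal if and only if the manifold is not $\Sigma(2,3,5)$, $\Sigma(2,3,7)$ or $\Sigma(2,3,11)$.
\end{corollary}

\section{Contact Preliminaries}\label{s:contact}

Contact 3-manifolds are closed, connected, positive and cooriented. We write $Y\preceq Y'$ if there is a Stein cobordism with concave end $Y$ and convex end $Y'$. By Eliashberg's theorem, this holds exactly when $Y'$ is obtained from $Y$ by attaching Weinstein 1- and 2-handles \cite{CiE}. The relation is transitive.

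\subsection{Open books}
Let $S$ be a compact connected oriented surface with nonempty boundary, and let $\phi\in\Mod(S)$. We denote by $[S,\phi]$ the contact manifold supported by the open book $(S,\phi)$. It depends only on the conjugacy class of $\phi$. Every contact 3-manifold has this form, with $S$ of positive genus and $\partial S$ connected \cite{Gi}.

We use the same letter for a simple closed curve and for the right-handed Dehn twist along it. In a product, the rightmost factor acts first. Write $\phi\le\phi'$ if $\phi^{-1}\phi'$ is a product of right-handed twists. A conjugate of a twist is a twist, so this relation is preserved by multiplication on either side. Thus \emph{deleting a right-handed twist from any word makes it smaller}. We write $\sim$ for conjugacy, and $\phi\lesssim\phi'$ if $\phi\le\phi''\sim\phi'$ for some $\phi''$.

A \emph{chain} is a sequence of curves $c_1,\dots,c_n$ in which consecutive curves meet once and all other pairs are disjoint. The chain relation \cite{FM} says that $(c_1\cdots c_n)^{2n+2}$ for even $n$, and $(c_1\cdots c_n)^{n+1}$ for odd $n$, is the product of the boundary twists of a regular neighborhood of the chain. We also use the braid identities
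\begin{align}
(c_1\cdots c_n)^{n+1}&=(c_1\cdots c_{n-1})^{n}\,c_n\cdots c_1c_1\cdots c_n,\label{eq:full}\\
(c_1\cdots c_n)^{k}&=(c_1\cdots c_{n-1})^{k}\,c_nc_{n-1}\cdots c_{n-k+1}\qquad(1\le k\le n).\label{eq:power}
\end{align}
Throughout, $T$ is a one-holed torus with curves $a,b$ meeting once, and $\delta=(ab)^6$ is its boundary twist.

\begin{lemma}\label{l:order}
Let $S$ be a subsurface of $S'$ such that every component of its complement meets $\partial S'$. If $\phi\in\Mod(S)$ satisfies $\phi\lesssim\phi'$ in $\Mod(S')$, then $[S,\phi]\preceq[S',\phi']$.
\end{lemma}

\begin{proof}
The surface $S'$ is obtained from $S$ by attaching 1-handles, so $[S',\phi]$ is obtained from $[S,\phi]$ by attaching Weinstein 1-handles. A homologically nontrivial curve can be Legendrian realized on a page, and adding the twist along it is Legendrian surgery. A twist along a null-homologous curve is either trivial or, by the chain relation, a product of twists along nonseparating curves.
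\end{proof}

\subsection{Liouville sums}
A \emph{Liouville hypersurface} in $Y$ is a compact surface $R\subset Y$ on which some contact form restricts to a Liouville form $\lambda$. This means that $d\lambda>0$ and that $\lambda$ is positive on $\partial R$. Such a surface has a neighborhood $(R\times[0,\ell],dz+\lambda)$, which we call a \emph{flow box}. A subsurface of a page can be made into a Liouville hypersurface if every component of its complement meets the binding.

Suppose that $R$ is embedded in this way in both $Y$ and $Y'$. Avdek's \emph{Liouville sum} $Y\#_RY'$ is formed by removing the two flow boxes and gluing the resulting boundaries by reflection in $z$. It depends only on the isotopy classes of the two embeddings through Liouville hypersurfaces. We need two facts from \cite{Av}. The first is the main theorem of that paper, with the handle decomposition given by its proof. The second underlies its treatment of open books.

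\begin{enumerate}
\item[(L1)] The sum $Y\#_RY'$ is obtained from $Y\sqcup Y'$ by attaching one Weinstein $(k+1)$-handle for each $k$-handle of $R$. In particular, suppose that $R$ is obtained from $R_0$ by attaching 1-handles. Then $Y\#_RY'$ is obtained from $Y\#_{R_0}Y'$ by attaching one 2-handle for each of them, along the union of the two copies of its core.
\item[(L2)] The sum $Y\#_R[R,\phi]$, formed along a page of the second summand, is the result of cutting $Y$ along $R$ and regluing by $\phi$. In particular, if $R$ lies in a page of $[S,\phi_0]$, then $[S,\phi_0]\#_R[R,\phi]=[S,\phi_0\phi]$.
\end{enumerate}

The regluing in (L2) is the Thurston--Winkelnkemper interpolation. On a flow box $R\times[0,\ell]$ one replaces $dz+\lambda$ by
\begin{equation}\label{eq:TW}
dz+(1-\chi(z))\lambda+\chi(z)\phi^*\lambda,
\end{equation}
where $\chi$ rises slowly from $0$ to $1$, and attaches the top of the box by $\phi$. Nothing changes away from the support of $\phi$. The form \eqref{eq:TW} is contact once $\ell$ exceeds a constant depending only on $\phi$ and on the restriction of $\lambda$ to that support.

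\begin{lemma}\label{l:cancel}
Let $\gamma_1,\dots,\gamma_k$ be disjoint properly embedded arcs that cut $S$ into a connected surface $S_0$. Let $A\subset S_0$ be an annulus with homologically nontrivial core. Let $R\subset S$ be obtained from $A$ by attaching $k$ 1-handles, where the core of the $i$th handle crosses $\gamma_i$ once and misses $\gamma_j$ for $j\ne i$. Then, for $\phi_0\in\Mod(S_0)$ and $\phi\in\Mod(R)$,
\[
[S,\phi_0\phi]=[S_0,\phi_0]\#_A[R,\phi].
\]
\end{lemma}

\begin{proof}
The map $H_1(R)\to H_1(S)$ is injective, so every component of $S\setminus R$ meets $\partial S$. We may therefore regard $R$ as a Liouville hypersurface in a page of $[S,\phi_0]$. By (L1) and (L2), the manifold $[S,\phi_0\phi]$ is obtained from $[S,\phi_0]\#_A[R,\phi]$ by attaching $k$ 2-handles.

The manifold $[S,\phi_0]$ is in turn obtained from $[S_0,\phi_0]$ by attaching $k$ 1-handles away from $A$. The belt sphere of the $j$th of these meets each page in $\gamma_j$. So $[S,\phi_0\phi]$ is obtained from $[S_0,\phi_0]\#_A[R,\phi]$ by attaching $k$ 1-handles and $k$ 2-handles. The $i$th attaching circle meets the $i$th belt sphere transversely once and misses the others. Hence these Weinstein handles cancel in pairs \cite{CiE}.
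\end{proof}

\begin{lemma}\label{l:exchange}
Let $\phi\in\Mod(S)$, let $v\subset S$ be a homologically nontrivial curve, and let $w$ be a word in two letters. Attach a 1-handle $H$ to $S$, and let $u\subset S\cup H$ be a curve that runs once over $H$ and meets $v$ once.
\begin{enumerate}
\item The contact manifold $[S\cup H,\phi\,w(u,v)]$ does not depend on $H$ and $u$.
\item If a curve $u'\subset S$ meets $v$ once, then $[S\cup H,\phi\,w(u,v)]\preceq[S,\phi\,w(u',v)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify an annular neighborhood $A$ of $v$ with a neighborhood of $a$ in $T$, preserving orientations. This extends to an identification of a neighborhood of $u\cup v$ with $T$ that takes $u$ to $b$. Lemma~\ref{l:cancel} gives
\[
[S\cup H,\phi\,w(u,v)]=[S,\phi]\#_A[T,w(b,a)],
\]
which proves (1). For (2), identify $T$ with a neighborhood of $u'\cup v$ instead. By (L1), one 2-handle turns the sum along $A$ into the sum along $T$. By (L2), the latter is $[S,\phi\,w(u',v)]$.
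\end{proof}

The monodromy may be permuted cyclically. So Lemma~\ref{l:exchange} applies to a subword $w(u,v)$ in any position, provided that the other letters avoid $H$.

\section{Preliminaries on Brieskorn Singularities}\label{s:brieskorn}

\subsection{Milnor open books}
Let $F_{p,q}$ be the Milnor fiber of the plane curve singularity $x^p+y^q=0$, and let $\mu_{p,q}$ be its monodromy, which is a product of right-handed twists. The function $z$ defines a Milnor open book on $\Sigma(p,q,r)$, and this open book supports the canonical contact structure \cite{CNP}. It is the $r$-fold cyclic branched cover of the open book $(F_{p,q},\mu_{p,q})$ of $S^3$. Thus
\begin{equation}\label{eq:milnor}
\Sigma(p,q,r)=[F_{p,q},\mu_{p,q}^{\,r}].
\end{equation}
For $(p,q)=(2,3),(2,4),(2,5),(3,3),(3,4)$, the curve singularity has type $A_2$, $A_3$, $A_4$, $D_4$, $E_6$ respectively. In these cases $F_{p,q}$ is the plumbing of annuli along the Dynkin diagram. Up to conjugacy, $\mu_{p,q}$ is the product of the twists along their cores, in any order.

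\subsection{Comparing exponents}
We order triples coordinatewise.

\begin{lemma}\label{l:mono}
If $(p,q,r)\le(p',q',r')$, then $\Sigma(p,q,r)\preceq\Sigma(p',q',r')$.
\end{lemma}

\begin{proof}
Lemma~\ref{l:order} and \eqref{eq:milnor} give $\Sigma(p,q,r)\preceq\Sigma(p,q,r+1)$. The three exponents play symmetric roles.
\end{proof}

\begin{lemma}\label{l:list}
Let $2\le p\le q\le r$. If \eqref{eq:ineq} holds, then $(p,q,r)$ is greater than or equal to one of
\begin{equation}\label{eq:five}
(2,3,13),\quad(2,4,9),\quad(2,5,7),\quad(3,3,7),\quad(3,4,5).
\end{equation}
If it fails, then either $p=q=2$, or $(p,q,r)$ is less than or equal to one of
\begin{equation}\label{eq:cy}
(2,3,12),\quad(2,4,8),\quad(3,3,6),\quad(2,6,6),\quad(4,4,4).
\end{equation}
\end{lemma}

\begin{proof}
The inequality fails exactly for the following ordered triples: $(2,2,r)$; $(2,3,r)$ with $r\le12$; $(2,4,r)$ with $r\le8$; $(2,5,r)$ and $(2,6,r)$ with $r\le6$; $(3,3,r)$ with $r\le6$; $(3,4,4)$; and $(4,4,4)$. Both claims can be read off from this list.
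\end{proof}

\section{Construction of Stein Cobordisms}\label{s:construction}

\subsection{The model surfaces}
Fix $h\ge1$, and use coordinates $(s,t)$ on the torus $\mathbb R^2/\mathbb Z^2$. Remove small discs $D_1,\dots,D_h$, centered in this order on the circle $s=1/4$. Remove also a long thin disc $D_0$ along the circle $s=3/4$, which meets every horizontal circle through the other discs. We choose all the discs to miss the circle $t=0$. Call the resulting surface $S_h$. It contains the curves
\[
a=\{s=0\},\qquad d=\{s=1/2\},\qquad b=\{t=0\},
\]
and curves $v_1,\dots,v_h$ parallel to $\partial D_1,\dots,\partial D_h$. We use two families of arcs.
\begin{itemize}
\item The arc $\gamma_i$ runs horizontally to the right from $D_i$ to $D_0$. It crosses $v_i$ and $d$.
\item For $i<h$, the arc $\beta_i$ runs vertically from $D_i$ to $D_{i+1}$, crossing $v_i$ and $v_{i+1}$. The arc $\beta_h$ runs horizontally to the left from $D_h$ to $D_0$, crossing $v_h$ and $a$.
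\end{itemize}
These $2h$ arcs are pairwise disjoint, and they have no other intersections with the named curves.

Attach a 1-handle $H_i$ at the ends of each $\beta_i$, closing this arc up to a curve $y_i$. The resulting surface $G_h$ has genus $h+1$ and connected boundary. It is a regular neighborhood of the chain
\begin{equation}\label{eq:chain}
v_1,\ y_1,\ v_2,\ y_2,\ \dots,\ v_h,\ y_h,\ a,\ b.
\end{equation}
The planar surface bounded by $a,v_1,\dots,v_h,d$ becomes an annulus when it is cut along the $\beta_i$. So $d$ is one boundary component of a neighborhood of the first $2h+1$ curves of \eqref{eq:chain}. Let $e$ be the other one. Define
\[
J=y_hv_h\cdots y_1v_1\,v_1y_1\cdots v_hy_h,\qquad
\psi_h=(baJab)(badb),\qquad Y_h=[G_h,\psi_h].
\]

\subsection{An upper bound for each genus}

\begin{lemma}\label{l:genus}
If $S$ has genus $h$ and connected boundary, then $[S,\phi]\preceq Y_h$ for every $\phi\in\Mod(S)$.
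\end{lemma}

\begin{proof}
Put $\tau=v_1y_1\cdots v_hy_h$, so that $(\tau a)^{2h+2}=de$. By \eqref{eq:full},
\[
(\tau ab)^{2h+3}=de\cdot baJab.
\]
Away from a collar of $\partial G_h$, the left side is the hyperelliptic involution of the chain. This involution preserves $a$ and exchanges $d$ with $e$. Hence $baJab$ fixes $a$ and takes $d$ to $e$. The element $badb$ exchanges $a$ and $d$, since $uv$ takes $u$ to $v$ whenever the curves $u,v$ meet once. Therefore $\psi_h(d)=a$ and $\psi_h(a)=e$.

The curves $a,d,e$ are disjoint. Conjugating by $a^md^{-m}$ thus gives
\[
\psi_h\sim a^{-m}d^{m}\,\psi_h\,a^md^{-m}=(de)^ma^{-2m}\,\psi_h\ge(de)^ma^{-2m}.
\]
Deleting letters from $de=(\tau a)^{2h+2}$ shows that $de\ge\tau^{2h+2}$ and that $de\ge a^4$. Taking $m=2n$, we obtain
\begin{equation}\label{eq:unbounded}
\psi_h\gtrsim(de)^n(de)^na^{-4n}\ge\tau^{(2h+2)n}\qquad\text{for every }n\ge0 .
\end{equation}

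Identify $S$ with a neighborhood of the first $2h$ curves of the chain. Its boundary twist is $\tau^{4h+2}$. This element is central in $\Mod(S)$ and satisfies $\tau^{4h+2}\ge v_1$, so $\tau^{4h+2}\ge c$ for every nonseparating curve $c\subset S$. Such twists generate $\Mod(S)$. Hence $\phi\le\tau^N$ for all large $N$, as in \cite[Lemma~4.3]{KO}. Now apply \eqref{eq:unbounded} and Lemma~\ref{l:order}.
\end{proof}

\subsection{Reduction to genus one}
Set
\[
w_h=b^{2h+2}a^2b^2a\,b^{2h},\qquad V=v_1\cdots v_h .
\]

\begin{lemma}\label{l:one}
We have $Y_h\preceq[S_h,w_h\,d\,V]$.
\end{lemma}

\begin{proof}
We start from $\psi_h\sim b^2aJa\,b^2a\,d$. The curve $y_1$ occurs only in the innermost subword $y_1v_1^2y_1$ of $J$, and no other letter runs over $H_1$. Replace $H_1$ by a handle attached at the ends of $\gamma_1$, and replace $y_1$ by the curve $u_1$ that closes up $\gamma_1$. By Lemma~\ref{l:exchange}(1), this does not change the contact manifold.

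The new subword $B_1=u_1v_1^2u_1$ commutes with $a$, with $b$, and with $v_i$ and $y_i$ for $i>1$. We can therefore move it to the right until it reaches $d$. The innermost subword is now $y_2v_2^2y_2$, and we repeat the procedure. After $h$ steps, the page is $S_h$ with a handle attached at the ends of each $\gamma_i$, and the monodromy is
\[
b^2a^2b^2a\;B_1\cdots B_h\;d,\qquad B_i=u_iv_i^2u_i .
\]

The braid relation gives $B_i\le u_iv_iu_iv_iu_i=u_i^2v_iu_i^2$. Put $U=u_1^2\cdots u_h^2$. The curves $u_i$ are disjoint from one another, from $a$ and $b$, and from $v_j$ for $j\ne i$. So the monodromy is at most
\[
b^2a^2b^2a\;UVU\,d\ \sim\ b^2a^2b^2a\;V\,UdU .
\]

By Lemma~\ref{l:exchange}(2), we may remove the handle carrying $u_h$ and replace the subword $u_h^2du_h^2$ by $b^2db^2$, at the cost of a Stein cobordism. Since $b$ commutes with every $u_i$, we can then do the same for $u_{h-1},\dots,u_1$. We reach the page $S_h$ with monodromy $b^2a^2b^2a\,V\,b^{2h}d\,b^{2h}$. As $V$ is central in $\Mod(S_h)$, this is conjugate to $w_hdV$.
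\end{proof}

The next lemma removes the extra boundary components. The idea is to wind the planar part of $S_h$ through the pages of a genus one open book, like a spiral staircase with $h$ turns.

\begin{lemma}\label{l:spiral}
For every word $w$ in $a$ and $b$, we have $[S_h,w\,d\,V]\preceq[T,w\,a\,\delta^h]$.
\end{lemma}

\begin{proof}
Cutting $S_h$ along $\gamma_1,\dots,\gamma_h$ leaves a one-holed torus containing $a$ and $b$, which we identify with $T$. Let $P\subset S_h$ be the planar surface bounded by $a,v_1,\dots,v_h,d$, slightly enlarged so that these curves lie in its interior. It is obtained from an annular neighborhood $A$ of $a$ by attaching $h$ 1-handles with cocores $\gamma_i\cap P$. Put $Y=[T,w]$. By Lemma~\ref{l:cancel},
\begin{equation}\label{eq:sumA}
[S_h,w\,d\,V]=Y\#_A[P,dV].
\end{equation}
We will extend $A$ to a Liouville hypersurface $P\subset Y$ such that
\begin{equation}\label{eq:sumP}
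Y\#_P[P,dV]=[T,w\,a\,\delta^h].
\end{equation}
The lemma then follows from (L1).

Fix a Liouville form $\lambda$ on $T$ that restricts to the standard form $\varrho\,d\vartheta$ on $A=[-\epsilon,\epsilon]\times S^1$. Fix also a collar $E$ of $\partial T$ that is disjoint from $A$. For any $L>0$, the Thurston--Winkelnkemper construction provides a flow box
\[
\bigl(T\times[-L,(h+1)L],\ dz+\lambda\bigr)\subset Y
\]
whose slices lie in pages.

Let $\pi\colon\widetilde T\to T$ be the infinite cyclic cover given by the intersection number with $a$. The annulus $A$ lifts to annuli $A_i$, $i\in\mathbb Z$. Between $A_{i-1}$ and $A_i$ lies a pair of pants containing one lift $E_i$ of $E$. Identify $P$ with the part of $\widetilde T$ from $A_0$ to $A_h$, both included. We do this so that $A=A_0$, the curve $d$ is the core of $A_h$, and $v_i$ is the core of $E_i$. The direction of the numbering is chosen so that the identification preserves orientation and $\pi|_A$ is the identity.

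Choose a function $f\colon\widetilde T\to\mathbb R$ that increases by $L$ under the deck transformation $A_i\mapsto A_{i+1}$. We require that $f=iL$ on $A_i$, that $f=(i-\frac12)L$ on $E_i$, and that $f(P)=[0,hL]$. Consider the map
\[
P\times[-L/5,L/5]\longrightarrow Y,\qquad(y,\zeta)\longmapsto(\pi(y),f(y)+\zeta).
\]
It is an embedding, because the values of $f$ at distinct points of a fiber of $\pi$ differ by at least $L$. It pulls $dz+\lambda$ back to $d\zeta+\lambda_P$, where $\lambda_P=\pi^*\lambda+df$. Now $d\lambda_P=\pi^*d\lambda>0$. Near $\partial P$ we have $df=0$, so $\lambda_P=\pi^*\lambda$ there, and this is positive on $\partial P$. Thus $P$ is a Liouville hypersurface extending $A\times\{0\}$, and the map above is a flow box around it.

Represent $dV$ by twists supported in the interiors of $A_h,E_1,\dots,E_h$. On these annuli $\lambda_P=\pi^*\lambda$ does not depend on $L$. So for large $L$ we can perform the regluing \eqref{eq:TW} in this flow box. It changes $Y$ only in the pairwise disjoint boxes
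\[
E\times\bigl[(i-\tfrac7{10})L,\,(i-\tfrac3{10})L\bigr]\quad(1\le i\le h),\qquad
A\times\bigl[(h-\tfrac15)L,\,(h+\tfrac15)L\bigr].
\]
In each of the first $h$ boxes the change is the regluing of a page by $\delta$. In the last box it is the regluing of a page by $a$. By (L2), this proves \eqref{eq:sumP}.
\end{proof}

For any two curves $a,b$ meeting once, put
\[
\theta=(ab)^3=a^2ba^2b=ba^2ba^2=ab^2ab^2=b^2ab^2a .
\]
This element commutes with $a$ and $b$. Note that $w_1=b^4a\,(ab^2ab^2)=\theta b^4a$.

\begin{corollary}\label{cor:max}
The contact manifolds $[S_1,\theta b^4a\,d\,v_1]$ and $[T,\theta b^4a^2\delta]$ are maximal.
\end{corollary}

\begin{proof}
Any contact 3-manifold $Y$ has an open book of some genus $h\ge1$ with connected binding. Lemmas~\ref{l:genus}, \ref{l:one} and~\ref{l:spiral} give $Y\preceq Y_h\preceq[T,w_ha\delta^h]$. The last open book has genus one and connected binding. Applying the same three lemmas with $h=1$, we get
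\[
[T,w_ha\delta^h]\preceq Y_1\preceq[S_1,w_1dv_1]\preceq[T,w_1a\delta].\qedhere
\]
\end{proof}

\subsection{The five smallest singularities}
For a chain $a,b,c$, put
\[
\omega(a,b,c)=\theta b^4ac,\qquad\nu=cba^2bc .
\]
The element $\nu$ commutes with $a$ and $b$, and $(abc)^4=\theta\nu$ by \eqref{eq:full}. Within the group generated by the chain,
\[
\omega(a,b,c)\sim\theta\,ac\,b^4\sim ac\,\theta\,b^4 .
\]

The surface $S_1$ is a regular neighborhood of the chain $a,b,d$. Its hyperelliptic involution preserves these three curves and exchanges the two boundary components. So Corollary~\ref{cor:max} and Lemma~\ref{l:order} give the following criterion.

\begin{itemize}
\item[$(*)$] Let $F$ be a plumbing of annuli along a tree, let $a,b,c$ be a chain of its core curves, and let $v$ be either boundary component of a neighborhood of this chain. If $\omega(a,b,c)\,v\lesssim\phi$, then $[F,\phi]$ is maximal.
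\end{itemize}

\begin{lemma}\label{l:five}
For each triple in \eqref{eq:five}, the link $\Sigma(p,q,r)$ is maximal.
\end{lemma}

\begin{proof}
We use the open books \eqref{eq:milnor}. Every inequality between words below comes from deleting letters, or from the chain relation or the star relation.

\smallskip\noindent\emph{The case $(2,3,13)$.}
We have $b^4a^2\le b^2ab^2a\cdot a=\theta a$. Since $\delta=\theta^2$,
\begin{equation}\label{eq:2313}
\theta b^4a^2\delta\le(ab)^{12}a\le(ab)^{13}.
\end{equation}
The claim follows from Corollary~\ref{cor:max} and Lemma~\ref{l:order}.

\smallskip\noindent\emph{The case $(2,4,9)$.}
The monodromy is $(abc)^5(abc)^4$, and $(abc)^4\ge v$. Moreover
\[
(abc)^5=\theta a\,\nu\,bc=\theta\,ac\,ba^2b\,cbc=\theta\,ac\,ba^2b\,bcb\ge\theta\,ac\,b^4 .
\]
As $v$ commutes with $a,b,c$, the criterion $(*)$ applies.

\smallskip\noindent\emph{The case $(2,5,7)$.}
Let $a,b,c,c'$ be the $A_4$ chain. By \eqref{eq:power}, the monodromy is
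\[
(abcc')^7=(abc)^4\,c'cba\,(abc)^3\,c'cb\ \ge\ v\cdot cba\,(abc)^3\,cb .
\]
We use the identities $(abc)^2=abab\,cb$, $\ abab=a^2ba$ and $c^2bc=bcb^2$. They give
\begin{align*}
cba\,(abc)^3\,cb&=\nu\,abab\,cbcb=abab\;c\,ba^2b\;c^2bcb\\
&=a^2ba\;c\,ba^2b\;bcb^3\ \ge\ a^3c\,ba^2b\,b^4=ac\,\theta\,b^4 .
\end{align*}
Again $(*)$ applies.

\smallskip\noindent\emph{The case $(3,3,7)$.}
The page is a three-holed torus. It contains disjoint curves $a,c,d$, each meeting $b$ once, which cut it into three pairs of pants. Put
\[
Q=ac,\qquad C=Qbd,\qquad\sigma=QbQ .
\]
The monodromy is $C^7$. By the star relation \cite{FM}, $C^3$ is the product of the three boundary twists. One of these, $v$, bounds a pair of pants with $a$ and $c$. So it suffices to show that $C^4\gtrsim\omega(a,b,c)$.

The element $\sigma$ commutes with $b$, and $(\sigma b)^2=(abc)^4=\theta\nu$. Also
\begin{equation}\label{eq:C2}
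C^2=QbQ\,dbd=\sigma\,bdb .
\end{equation}
Therefore $C^4\ge\sigma b^2\sigma b^2=\theta\nu\,b^2\sim\theta\nu\,a^2$. Finally
\[
\nu a^2=c\,\theta\,c\ge c\,ab^2ab^2\ge ac\,b^4 .
\]

\smallskip\noindent\emph{The case $(3,4,5)$.}
The $E_6$ configuration is obtained from the previous one by adding a curve $a'$ meeting $a$ and a curve $c'$ meeting $c$. Keep $Q$, $C$ and $\sigma$, and put $Q'=a'c'$. The monodromy is $(Q'C)^5$.

We have $Q'QQ'=QQ'Q$, and $Q'$ commutes with $b$ and $d$. The element $\rho=Q'\sigma Q'$ commutes with $b$. It also commutes with $Q$, because
\[
Q'Qb\,(QQ'Q)=Q'Qb\,(Q'QQ')=(Q'QQ')\,bQQ'=Q\rho .
\]
Using \eqref{eq:C2}, we find
\[
(Q'C)^2=QQ'C^2,\qquad(Q'C)^3=QQ'C^2Q'C=Q\rho\,bdb\,C .
\]
Furthermore $bdb\,CQ=bd\,b\sigma\,d=bd\,\sigma b\,d=bQ\,dbQbd$. Hence
\begin{align*}
(Q'C)^5&=Q\rho\,(bdb\,CQ)\,Q'C^2=QbQ\;\rho\;dbQbd\;Q'C^2\\
&=\sigma\,Q'\sigma\,db\,(Q'QQ')\,bd\,C^2=\sigma\,Q'\sigma\,dbQ\,Q'\,C^3 .
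\end{align*}

Now let $v$ be the boundary curve of the three-holed torus that bounds a pair of pants with $a$ and $d$. Then $C^3\ge v$, and $v$ is disjoint from $a,b,c,d$ and $c'$. Deleting both letters $a'$ and permuting cyclically, we get
\[
(Q'C)^5\gtrsim bQ\,(c'\sigma c')\,\sigma\,d\,v .
\]
Since $\sigma=abcba$, we have $c'\sigma c'=ab\,cc'c\,ba\ge abc^2ba$. So
\[
bQ\,(c'\sigma c')\,\sigma\ \ge\ ba^2\,cbc\,\nu\,ba=ba^2b\;c\nu\;b^2a .
\]
Because $\nu$ commutes with $a^2b$,
\[
c\nu=c\,a^2b\,\nu\,b^{-1}a^{-2}=a^2\,bcb\,ba^2bc\,b^{-1}a^{-2}\ \ge\ a^2b^3a^2b\,b^{-1}a^{-2}=a^2b^3 .
\]
Combining these inequalities gives
\[
(Q'C)^5\gtrsim ba^2ba^2\,b^5a\,d\,v\ \ge\ \omega(a,b,d)\,v .
\]
The criterion $(*)$ applies to the chain $a,b,d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Combine Lemmas~\ref{l:mono}, \ref{l:list} and~\ref{l:five}.
\end{proof}

\section{Calabi--Yau caps and Stein cobordism obstructions}\label{s:obstruction}

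\subsection{Calabi--Yau caps}
A \emph{Calabi--Yau cap} of $Y$ is a compact symplectic 4-manifold with concave boundary $Y$ and torsion first Chern class. Li, Mak and Yasui proved that if $Y$ has such a cap, then the Betti numbers of the exact fillings of $Y$ are uniformly bounded \cite[Theorem~1.3]{LMY}.

\begin{lemma}\label{l:cap}
For each triple in \eqref{eq:cy}, the link $\Sigma=\Sigma(p,q,r)$ has a Calabi--Yau cap.
\end{lemma}

\begin{proof}
In each case $p$ and $q$ divide $r$. The circle acts on $\Sigma$ with weights $(r/p,r/q,1)$. This action preserves the canonical contact structure and is positively transverse to it, so it is the Reeb flow of a contact form. Take a compact piece $\Sigma\times[0,1]$ of the symplectization and collapse the orbits in its convex end. This symplectic cut \cite{Le} is a symplectic orbifold $N$ with concave boundary $\Sigma$. It is an orbifold disc bundle over the symplectic curve $D=\Sigma/S^1$, and $D\cdot D=pq/r$.

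For the first three triples, $D$ is a torus with $1$, $2$ and $3$ cone points of order two respectively. For the last two, it is a smooth curve of genus $2$ and $3$ respectively. So the orbifold Euler characteristic of $D$ is $-\frac12,-1,-\frac32,-2,-4$ in the five cases. It always equals $-pq/r$, and the adjunction formula gives $\langle c_1(N),[D]\rangle=0$.

The singular points of $N$ are the cone points of $D$, and each is modeled on $\mathbb C^2/\pm1$. The complement of the origin in this model is symplectomorphic to the complement of the zero section in $T^*S^2$. We may therefore replace each singular point by a Lagrangian sphere, which produces a smooth cap. Its rational second homology is spanned by $[D]$ and these spheres. The first Chern class vanishes on all of them, so it is torsion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}
Gluing an exact cobordism to an exact filling gives an exact filling, and it does not decrease $b_2^+$. Thus a bound for $b_2^+$ on the exact fillings of $Y'$ also holds for every $Y$ that is exactly cobordant to $Y'$.

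Suppose that \eqref{eq:ineq} fails. If $p=q=2$, then $\Sigma(p,q,r)$ has a planar open book by \eqref{eq:milnor}, and its symplectic fillings have $b_2^+=0$ by Etnyre's theorem \cite{Et}. Otherwise Lemmas~\ref{l:mono}, \ref{l:list} and~\ref{l:cap} show that $\Sigma(p,q,r)$ is Stein cobordant to a link with a Calabi--Yau cap. In both cases $b_2^+$ is bounded on its exact fillings.

On the other hand, there are Stein domains with arbitrarily large $b_2^+$, such as boundary connected sums of copies of the Milnor fiber of $x^2+y^3+z^7$. By Theorem~\ref{thm:max}, their boundaries are Stein cobordant to $\Sigma(2,3,13)$. So $b_2^+$ is unbounded on the Stein fillings of $\Sigma(2,3,13)$, and no exact cobordism leads from it to $\Sigma(p,q,r)$. \qed

\section{Examples}\label{s:examples}

\subsection{Seifert homology spheres}
We prove Corollary~\ref{cor:seifert}. For $n=3$ it follows from Theorems~\ref{thm:max} and~\ref{thm:sharp}. Indeed, the only pairwise coprime triples for which \eqref{eq:ineq} fails are $(2,3,5)$, $(2,3,7)$ and $(2,3,11)$.

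Let $n\ge4$. The manifold $\Sigma(a_1,\dots,a_{n-1})$ is the link of a Brieskorn complete intersection. Let $g$ be a generic linear combination of the monomials $z_i^{a_i}$ on this singularity, and let $(F,\mu)$ be its Milnor open book. Adding the equation $z_n^{a_n}=g$ gives the singularity with link $\Sigma(a_1,\dots,a_n)$. As in \eqref{eq:milnor}, this link is $[F,\mu^{a_n}]$.

We have $[F,\mu^{k+1}]=[F,\mu^k]\#_F[F,\mu]$, and $[F,\mu]$ is Stein fillable. So (L1) gives $[F,\mu^k]\preceq[F,\mu^{k+1}]$, and therefore
\[
\Sigma(a_1,\dots,a_{n-1})\preceq\Sigma(a_1,\dots,a_n).
\]
Reorder the exponents so that $a_1,a_2,a_3$ are the three largest. By coprimality they are at least $3$, $5$ and $7$ in some order. Hence $\Sigma(a_1,a_2,a_3)$ is maximal, and so is $\Sigma(a_1,\dots,a_n)$. \qed

\subsection{Stein fillings of $\Sigma(2,3,13)$}
Gluing the cobordism of Theorem~\ref{thm:max} to a filling shows that every Stein domain of complex dimension two is, up to deformation, a subdomain of a Stein filling of $\Sigma(2,3,13)$. The threshold is crossed by a single Dehn twist. The manifold $[T,(ab)^{12}]=\Sigma(2,3,12)$ has a Calabi--Yau cap, whereas $[T,(ab)^{12}a]$ is maximal by \eqref{eq:2313}.

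Any two links satisfying \eqref{eq:ineq} are Stein cobordant in both directions. Consequently the multiplicity, the Milnor number and the geometric genus all fail to be monotone under Stein cobordisms, although each is semicontinuous under deformations of hypersurface singularities.

Our results do not classify the maximal links among all normal surface singularities. For the links $\Sigma(p,q,r)$, they show that maximality is equivalent to having Stein fillings with unbounded $b_2^+$. We do not know whether this holds in general.

\begin{question}
Suppose that the link of a normal surface singularity has Stein fillings with arbitrarily large $b_2^+$. Must it be maximal?
\end{question}

\end{document}
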